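\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]

\newcommand{\with}{\quad\hbox{with}\quad}
\newcommand{\andf}{\quad\hbox{and}\quad}
\DeclareMathOperator{\dist}{dist}

\title[Pinch-off for one-dimensional Navier-Stokes equations]{Finite time pinch-off for the one-dimensional Navier-Stokes equations of viscous jets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compressible Navier-Stokes, one-dimensional, viscous jets, pinch-off, singularity formation}
\subjclass[2020]{35Q35, 35B44, 76N10, 76D45}

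\begin{document}

\begin{abstract}
The Eggers-Dupont model for a viscous jet with surface tension is the one-dimensional barotropic Navier-Stokes system with viscosity $\mu=\rho$ and pressure $P=-\sqrt\rho,$ where $\sqrt\rho$ is the radius of the jet. Computations have long indicated that the radius can vanish in finite time but, as far as we know, this has been proved only when inertia is neglected.

We prove it for the full system. On the line and on every torus, there are arbitrarily small $\cC^\infty$ perturbations of the cylinder at rest that pinch off in finite time, at a single point. The key is that the equations obey a maximum principle if the velocity is prescribed at the initial time and the effective velocity at the final time. We also exhibit a set of rough periodic profiles, dense in critical Besov spaces, that pinch off whatever the initial velocity.
\end{abstract}
\maketitle

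This paper is about the formation of singularities in the system
\begin{equation}\label{eq:NS}
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\[4pt]
(\rho u)_t+(\rho u^2)_x-(\mu(\rho)u_x)_x+P(\rho)_x=0,
\end{array}\right.
\end{equation}
with density $\rho>0$ and velocity $u.$ The variable $x$ runs over the line or a torus.

For increasing pressure laws, there is a large literature on global regularity. Constant viscosities were treated by Kanel' \cite{Kanel} and by Kazhikhov and Shelukhin \cite{KS}, and Hoff and Smoller \cite{HS} showed that even weak solutions then create no vacuum. For $\mu=\rho^\alpha$ and $P=\rho^\gamma,$ global strong solutions were obtained by Mellet and Vasseur \cite{MV} if $\alpha<1/2.$ After works by Haspot \cite{Haspot} and by Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP}, Burtea and Haspot \cite{BH} covered smooth data for all $\alpha>1/2$ and $\gamma\geq\max(1,\alpha).$

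Recently, Danchin \cite{Danchin} considered arbitrary smooth functions $\mu>0$ and $P,$ with data in critical Besov spaces. His local theory requires no sign condition on $P'.$ His global theorem applies to small perturbations of a state $(\bar\rho,0)$ such that $P'(\bar\rho)>0.$ This raises the question of whether the local solutions can really break down when these hypotheses fail. The imploding solutions of \cite{MRRS,CLZ} give no indication, since they rely on geometric focusing in dimension three.
\medbreak
The question is of particular interest for
\begin{equation}\label{eq:laws}
\mu(\rho)=\rho\andf P(\rho)=-\sqrt\rho.
\end{equation}
In terms of $h:=\sqrt\rho,$ System \eqref{eq:NS} then reads
\begin{equation}\label{eq:jet}
\left\{\begin{array}{l}
h_t+uh_x+\frac12hu_x=0,\\[4pt]
u_t+uu_x+(h^{-1})_x=h^{-2}(h^2u_x)_x.
\end{array}\right.
\end{equation}
These are the equations derived by Eggers and Dupont \cite{ED} for an axisymmetric liquid jet of radius $h,$ at leading order in the slenderness. The physical constants and the reference radius have been scaled to one. Here, vacuum means that the jet breaks.

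Eggers \cite{Eggers} computed a self-similar solution of \eqref{eq:jet} whose minimal radius is proportional to $T-t.$ It has become the standard description of drop formation, and other profiles were computed in \cite{BLS}. On the rigorous side, it is proved in \cite{CDNP} that a smooth periodic solution can be continued as long as $h$ stays away from zero. Finite time breakup is known if the term $u_t+uu_x$ is removed, in which case the system reduces to a nonlocal ordinary differential equation (see Renardy \cite{Renardy} and Fontelos \cite{Fontelos}). This does not settle the matter for \eqref{eq:jet}, because the omitted term becomes dominant along the inertialess similarity solution of Papageorgiou \cite{Papa}. To our knowledge, it was not known whether any smooth finite energy solution of \eqref{eq:jet} pinches off. We shall prove that some do, and that they can start arbitrarily close to equilibrium.
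\medbreak
As in \cite{Danchin}, we work with the mass variable $y,$ defined by $dy=\rho\,dx-\rho u\,dt.$ We denote by $v$ the velocity in the coordinates $(t,y),$ and keep the letters $\rho$ and $h.$ With $\eta:=1/\rho,$ Equations \eqref{eq:jet} become
\begin{equation}\label{eq:lag}
\left\{\begin{array}{l}
\eta_t-v_y=0,\\[4pt]
v_t-(\rho^2v_y)_y=h_y.
\end{array}\right.
\end{equation}
Since $\rho_t=-\rho^2v_y,$ the effective velocity $w:=v+\rho_y$ (see \cite{Kanel,BD,Haspot}) satisfies $w_t=h_y.$ Hence
\begin{equation}\label{eq:vw}
\left\{\begin{array}{l}
v_t-(\rho^2v_y)_y+\kappa v=\kappa w,\\[4pt]
-w_t+\kappa w=\kappa v
\end{array}\right.\with \kappa:=\frac1{2h}\cdotp
\end{equation}
Thus $v$ relaxes to $w$ as time increases, while $w$ relaxes to $v$ as time \emph{decreases}. Our construction rests on this observation.

\section{Results}\label{s:results}

In what follows, $\Omega$ stands for $\R$ or for $\R/2M\Z$ with any $M>0.$ By a smooth solution on $[0,T)$ we mean a solution with $h>0$ and $(h-1,u)\in\cC([0,T);H^k(\Omega))$ for all $k\in\N.$ It is classical that such a solution is determined by its initial data. Our main result is the following.

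\begin{thm}\label{thm:main}
For every $T\geq1,$ there exists a positive even function $h_0\in\cC^\infty(\Omega)$ satisfying
\begin{equation}\label{eq:small}
\|h_0-1\|_{H^k(\Omega)}\leq C_k\,T^{-1/4}\quad\hbox{for all }\ k\in\N,
\end{equation}
with $C_k$ depending only on $k$ and $\Omega,$ such that Equations \eqref{eq:jet} with data $(h_0,0)$ have a smooth solution $(h,u)$ on $[0,T),$ and
$$\lim_{t\to T}h(t,0)=0.$$
Moreover, $h\leq\sqrt2,$ the function $t\mapsto h(t,0)$ is nonincreasing, and $h$ extends continuously to $[0,T]\times\Omega.$ On $([0,T]\times\Omega)\setminus\{(T,0)\},$ the solution is $\cC^\infty$ and $h$ is positive.
\end{thm}

\begin{rmk}
Taking $T$ large, we see that every $\cC^\infty$ neighborhood of the cylinder contains a jet that breaks in finite time after being released from rest. In particular, without the stability condition $P'(\bar\rho)>0,$ no smallness assumption in $H^k$ or in the critical space $\dot B^{1/2}_{2,1}\times\dot B^{-1/2}_{2,1}$ ensures that the local solutions of \cite{Danchin} are global. On the line, our perturbations have nonzero mean, so they do not satisfy the additional low frequency condition of the global theorem therein.
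\end{rmk}

\begin{rmk}
Our solutions are not those of Eggers. They go through infinitely many nested necks, and $h(t,0)\leq3(T-t)^{40/39}$ along a sequence of times tending to $T.$ We make no claim about their stability. Their slope does not remain small, and the theorem concerns \eqref{eq:jet} only, not the three-dimensional free boundary problem.
\end{rmk}

The data of Theorem \ref{thm:main} are finely tuned. At the low regularity allowed by the critical framework, no tuning is needed. Let $\T:=\R/\Z.$ We say that $(\rho,v)$ is a \emph{finite energy solution} of \eqref{eq:lag} on $[0,T)\times\T$ if $\rho$ is continuous and positive, $v$ belongs to $\cC([0,T);L^2)\cap L^2_{loc}([0,T);H^1),$ and the equations hold in the sense of distributions. For $0<\sigma<1/2,$ consider the van der Waerden type function
$$W_\sigma(y):=\sum_{n\geq0}10^{-n\sigma}\dist(10^ny,\Z),$$
which belongs to $\cC^\sigma(\T).$

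\begin{thm}\label{thm:rough}
Let $\rho_0=\bar\rho_0+\delta W_\sigma$ with $\bar\rho_0\in\cC^{1/2}(\T)$ positive, $\delta>0$ and $0<\sigma<1/2.$ For any $v_0\in L^2(\T),$ Equations \eqref{eq:lag} have a maximal finite energy solution with data $(\rho_0,v_0).$ Every such solution has a finite lifespan $T^*$ and a bounded density, and
$$\liminf_{t\to T^*}\ \min_{y\in\T}\rho(t,y)=0.$$
\end{thm}

\begin{rmk}
As $\cC^\sigma(\T)$ is embedded in $B^{1/p}_{p,1}(\T)$ if $\sigma>1/p,$ these profiles are dense among the positive functions of the critical space $B^{1/p}_{p,1}(\T),$ for every $p\in(2,\infty).$
\end{rmk}

Let us describe the proof of Theorem \ref{thm:main}. In place of the Cauchy problem, we solve \eqref{eq:vw} with $v$ given at time $0$ and $w$ given at time $T.$ This problem has a maximum principle, which forces all particles to move away from the origin. We choose $w(T)$ so that the final density resembles an infinite staircase going down to zero. The initial density is then an unknown, and the point is to show that it is smooth.

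Backward in time, the second equation of \eqref{eq:vw} damps the irregularities of $w$ by the factor $\exp(-\int dt/2h).$ Each step of the staircase is a thread which is so long that it stays thin for a time much larger than its radius. The resulting damping beats any power of the size of the next step. The threads are nevertheless short enough for inertia to be controlled by an $L^4$ estimate of the velocity.

Prescribing the unstable component of a solution at the final time is the idea of the Lyapunov-Perron method, and forward-backward systems are familiar from mean field games \cite{LL}. Cascades of necks in viscous threads were described by Brenner, Shi and Nagel \cite{BSN}, on the basis of experiments and computations. The principle of obtaining smoothness by letting each scale amplify the next one appears, for other equations, in the work of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}.
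\medbreak
In Section \ref{s:bvp}, we solve the forward-backward problem for staircases with finitely many steps. In Section \ref{s:smooth}, we prove estimates of all orders that are independent of the number of steps, and deduce Theorem \ref{thm:main}. Section \ref{s:rough} is devoted to Theorem \ref{thm:rough}. A quantitative form of a classical parabolic estimate is given in the Appendix.

\section{The forward-backward problem}\label{s:bvp}

Throughout Sections \ref{s:bvp} and \ref{s:smooth}, a number $b\in(0,1]$ is fixed, and we consider parameters
$$M\geq2b,\qquad T\geq1\andf N\in\N.$$
Solutions of \eqref{eq:lag} will be $2M$-periodic in $y,$ with $\rho$ even and $v$ odd. We may thus restrict ourselves to $y\in[0,M],$ and $v$ and $w$ vanish at both endpoints. We use the notation
$$X(t,y):=\int_0^y\eta,\qquad \Phi(t,y):=\int_0^yv\andf \Psi(t,y):=\int_0^yw,$$
so that $X$ is the Eulerian position of the particle $y.$ For a smooth solution,
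\begin{equation}\label{eq:id}
X_t=v,\qquad \rho(t,y)=\rho(t,0)+\Psi-\Phi\andf \Psi_t=h(t,y)-h(t,0).
\end{equation}

Let $\lambda_0\in(0,1/2)$ be a small number, to be chosen in terms of $b$ only. We set
$$\beta:=\frac8{11},\qquad\lambda_{n+1}:=\lambda_n^{80}\andf m_n:=\lambda_n^{110},\quad\hbox{so that}\quad m_n^\beta=\lambda_{n+1}.$$
The $n$-th thread will have mass of order $\lambda_n^{110},$ radius of order $\lambda_n^{40}$ and length of order $\lambda_n^{30}.$ It will live for a time at least $\lambda_n^{39}.$ These exponents have not been optimized.

Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty).$ For $y\geq0,$ we define
$$S_N(y):=\lambda_{N+1}+(1-\lambda_1)\chi\Bigl(\frac y{m_0}\Bigr)+\sum_{n=1}^N(\lambda_n-\lambda_{n+1})\chi\Bigl(\frac y{m_n}\Bigr)$$
and $\omega_N(y):=\bigl(\min\{1,\max(y,m_N)\}\bigr)^\beta.$ Note that for $0\leq n\leq N,$
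\begin{equation}\label{eq:steps}
S_N\leq\lambda_n^{80}\ \hbox{ on }\ [0,m_n/2]\andf S_N\geq\lambda_n\ \hbox{ on }\ [m_n,\infty).
\end{equation}
Consequently, for every $\theta\in[0,1],$ the function $S^\theta:=\theta S_N+1-\theta$ is smooth, nondecreasing, constant near $0,$ equal to $1$ on $[m_0,\infty),$ and satisfies $S^\theta\geq\omega_N.$

We say that a smooth solution of \eqref{eq:lag} on $[0,T]\times\R$ with the above symmetries is \emph{$\theta$-admissible} if there exists $A>0$ such that, on $[0,T]\times[0,M],$
\begin{gather}
v(0,y)=0,\qquad X(t,M)=M,\qquad \rho(T,y)+\Phi(T,y)=AS^\theta(y),\label{eq:bc}\\
v\geq0\andf w\geq0,\label{eq:sign}\\
\omega_N/10\leq\rho\leq2.\label{eq:boot}
\end{gather}
The last condition in \eqref{eq:bc} means that $w(T)=A(S^\theta)'$ and $\rho(T,0)=AS^\theta(0).$ Note that \eqref{eq:boot} implies $\kappa\geq1/3.$

\subsection{A priori estimates}

\begin{prop}\label{p:apriori}
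There exist $C_1\geq1$ and $y_*\in(0,b],$ depending only on $b,$ with the following property. If $\lambda_0$ is small enough in terms of $b,$ then any $\theta$-admissible solution satisfies, for all $t\in[0,T],$
\begin{align}
&0\leq X(t,y)-y\leq L:=40\lambda_0^{30}&&\hbox{for }\ y\in[0,M],\label{eq:X}\\
&\|v(t)\|_{L^4(I)}\leq C_1&&\hbox{for all intervals }\ I\subset[0,M],\ |I|\leq1,\label{eq:L4}\\
&0\leq\Phi(t,y)\leq C_1y^{3/4}\leq y^\beta/100&&\hbox{for }\ y\in[0,y_*],\label{eq:Phi}\\
&|\rho(t,y)-1|\leq1/10&&\hbox{for }\ y\in[y_*,M].\label{eq:out}
\end{align}
Furthermore, $9/10\leq A\leq2,$ and both inequalities in \eqref{eq:boot} are strict.
\end{prop}

In the proof, $C$ denotes constants that depend only on $b.$ We may assume that $m_0\leq b.$

\subsubsection*{Step 1: the displacement of the particles}
At time $0,$ we have $\rho_y=w\geq0.$ Hence $X(0,\cdot)$ is concave and, as it coincides with $y$ at $0$ and $M,$ we get $X(0,y)\geq y.$

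At time $T,$ we have $\rho_y=-v\leq0$ on $[m_0,M].$ Hence $X(T,y)-y$ is convex on this interval, and it vanishes at $M.$ Together with \eqref{eq:boot}, this gives for all $y\in[0,M],$
$$X(T,y)-y\leq X(T,m_0)\leq\frac{10}{1-\beta}\,m_0^{1-\beta}\leq L.$$
Since $X_t=v\geq0,$ we obtain \eqref{eq:X}, as well as $\int_0^Tv(t,y)\,dt\leq L.$

Next, the second equation of \eqref{eq:vw} yields
\begin{equation}\label{eq:duhamel}
w(t,y)=E(t,T,y)\,w(T,y)+\int_t^TE(t,t',y)\,(\kappa v)(t',y)\,dt',
\end{equation}
where
$$E(t,t',y):=\exp\Bigl(-\int_t^{t'}\kappa(\tau,y)\,d\tau\Bigr).$$
As $w(T,y)=0$ for $y\geq m_0,$ the lower bound in \eqref{eq:boot} gives
\begin{equation}\label{eq:wout}
0\leq w(t,y)\leq2L\,(\min(y,1))^{-1/2}\quad\hbox{for }\ y\in[m_0,M].
\end{equation}
In particular, $w\leq1$ on $[b,M]$ if $\lambda_0$ is small.

\subsubsection*{Step 2: the velocity}
Let $I$ be as in \eqref{eq:L4}, and let $\zeta(y):=\exp(-\eps\dist(y,[0,2b]\cup I))$ for some $\eps\in(0,1].$ We put $z:=v^2$ and
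$$\cE:=\int_0^M\zeta z^2,\qquad\cD:=\int_0^M\zeta\rho^2z_y^2,\qquad\cO:=\int_b^M\zeta z^2,\qquad\cN:=\cD+\cO.$$
By the Sobolev inequality on $[b,2b],$ we have $z(t,b)^2\leq C\cN.$ An integration by parts gives
$$\int_0^bz^2\leq2b\,z(t,b)^2+4\int_0^by^2z_y^2,$$
and $y\leq10\rho$ on $[0,b].$ Hence $\cE\leq C\cN.$

Multiplying the momentum equation by $\zeta v^3,$ we find
\begin{equation}\label{eq:energy4}
\frac14\frac d{dt}\cE+\frac34\cD=-\frac12\int_0^M\zeta'\rho^2zz_y+\int_b^M\zeta v^3h_y+\int_0^bv^3h_y.
\end{equation}
The first term on the right is at most $\eps\sqrt{\cD\cE}\leq C\eps\cN.$ For the second one, we use $h_y=\kappa(w-v)$ and Young's inequality:
$$\int_b^M\zeta v^3h_y\leq\frac14\int_b^M\zeta\kappa(w^4-v^4)\leq\frac C\eps-\frac1{12}\cO.$$
For the last one, we write
$$\int_0^bv^3h_y=(hv^3)(t,b)-\frac32\int_0^bhvz_y\leq C\cN^{3/4}+\frac32\,\cD^{1/2}\Bigl(\int_0^b\eta z\Bigr)^{1/2}.$$
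By \eqref{eq:boot}, we have $X\eta\leq Cy^{1-2\beta}=Cy^{-5/11}$ on $[0,b],$ and this function is square integrable. Therefore,
$$\int_0^b\eta z=(Xz)(t,b)-\int_0^bXz_y\leq C\cN^{1/2}+\|X\eta\|_{L^2(0,b)}\cD^{1/2}\leq C\cN^{1/2}.$$
Altogether, \eqref{eq:energy4} becomes
$$\frac14\frac d{dt}\cE+\frac1{12}\cN\leq C\eps\cN+C\cN^{3/4}+\frac C\eps\cdotp$$
We fix $\eps$ small in terms of $b,$ and use $\cE\leq C\cN$ to get $\frac d{dt}\cE+C^{-1}\cE\leq C.$ As $\cE(0)=0,$ this proves \eqref{eq:L4}.

H\"older's inequality then gives $\Phi\leq C_1y^{3/4}$ on $[0,b].$ Because $\beta<3/4,$ one can choose $y_*$ so that \eqref{eq:Phi} holds.

\subsubsection*{Step 3: the density}
We decrease $\lambda_0$ so that $m_0\leq y_*,$ $\sqrt L\leq b$ and, by \eqref{eq:wout}, $w\leq1$ on $[y_*,M].$ As $\rho_y=w-v,$ it follows that
$$|\rho(t,y)-\rho(t,y')|\leq(C_1+1)|y-y'|^{3/4}\quad\hbox{if }\ y,y'\in[y_*,M]\ \hbox{ and }\ |y-y'|\leq1.$$
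By \eqref{eq:X}, every subinterval of $[y_*,M]$ of length $\sqrt L$ contains a point at which $|\eta-1|\leq\sqrt L.$ Hence $|\rho-1|\leq CL^{3/8}$ on $[y_*,M],$ which gives \eqref{eq:out} for small $\lambda_0.$ Since $A=\rho(T,y_*)+\Phi(T,y_*),$ the bounds on $A$ follow.

Let now $0<y\leq y_*.$ From \eqref{eq:bc} and \eqref{eq:Phi}, we get $\rho(T,\cdot)\geq\omega_N/2$ on $[0,y_*].$ Therefore,
$$X(t,y)\leq X(T,y)\leq\frac2{1-\beta}\,\frac y{\omega_N(y)}\leq\frac{8y}{\omega_N(y)}\cdotp$$
So there is $y'\in[0,y]$ with $\rho(t,y')\geq\omega_N(y)/8.$ The function $\rho+\Phi$ is nondecreasing in $y,$ since its derivative is $w.$ We conclude that
$$\Bigl(\frac18-\frac1{100}\Bigr)\omega_N(y)\leq\rho(t,y')-\Phi(t,y)\leq\rho(t,y)\leq\rho(t,y_*)+\Phi(t,y_*)\leq\frac65\cdotp$$
These bounds on $\rho$ extend to $y=0$ by continuity. Together with \eqref{eq:out}, they show that \eqref{eq:boot} is strict. \qed

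\subsection{Existence}

\begin{prop}\label{p:exist}
If $\lambda_0$ is as in Proposition \ref{p:apriori}, then there is a $1$-admissible solution for all $M\geq2b,$ $T\geq1$ and $N\in\N.$
\end{prop}

In this proof, constants may depend on all the parameters. Let $\cU$ be the set of $\rho\in\cC([0,T]\times[0,M])$ such that $\omega_N/10<\rho<2.$ It is bounded and open, and contains the constant function $1.$

\subsubsection*{Step 1: the linear problem}
Let $\rho\in\overline\cU$ and $\theta\in[0,1].$ We set
$$\kappa:=\frac1{2\sqrt\rho},\qquad A:=\frac{\rho(T,0)}{S^\theta(0)}\andf w_T:=A(S^\theta)'\geq0.$$
We claim that the linear system \eqref{eq:vw} has a unique bounded weak solution with $v=0$ at $t=0$ and at $y\in\{0,M\},$ and $w(T)=w_T.$

Indeed, \eqref{eq:duhamel} defines a map $v\mapsto w$ whose Lipschitz constant in $L^\infty$ is at most $1-\exp(-T\sup\kappa)<1.$ By the weak maximum principle, the first equation of \eqref{eq:vw} defines a linear map $w\mapsto v$ of norm at most $1.$ So the composition is a contraction. Both maps preserve the set of functions with values in $[0,\sup w_T],$ whence
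\begin{equation}\label{eq:mp}
0\leq v,\,w\leq\sup w_T.
\end{equation}

\subsubsection*{Step 2: a compact map}
If $F$ is Lipschitz on $[0,M],$ then $c\mapsto\int_0^M(c+F)^{-1}dy$ decreases from $+\infty$ to $0$ on $(-\min F,+\infty).$ Let $c(F)$ be the point at which it equals $M.$ By monotonicity, $|c(F)-c(F')|\leq\|F-F'\|_{L^\infty}.$ With $(v,w)$ given by Step 1, we define
$$\cT(\theta,\rho)(t,y):=c(F(t,\cdot))+F(t,y)\with F(t,y):=\int_0^y(w-v)(t,y')\,dy'.$$

The following bounds are uniform with respect to $(\theta,\rho)\in[0,1]\times\overline\cU.$ The functions $v,$ $w$ and $w_t$ are bounded, and $v$ is bounded in $L^2(0,T;H^1_0).$ By the De Giorgi-Nash theorem \cite[Chap. III]{LSU}, $v$ is also bounded in a H\"older space. Hence the range of $\cT$ is relatively compact in $\cC([0,T]\times[0,M]).$

The same bounds allow us to pass to the limit in \eqref{eq:duhamel} and in the equation of $v$ along any convergent sequence $(\theta_j,\rho_j).$ By the uniqueness in Step 1, the map $\cT$ is continuous.

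\subsubsection*{Step 3: fixed points are admissible solutions}
Assume that $\cT(\theta,\rho)=\rho,$ and extend $\rho,$ $v$ and $w$ by parity and periodicity. The extension of $w_T$ is smooth. We have $\rho_y=w-v,$ so that $\kappa(w-v)=h_y$ and the second equation of \eqref{eq:lag} holds.

Suppose that $\partial_y^j\rho$ is bounded for $j\leq k.$ As $v(0)=0,$ linear parabolic theory (energy estimates and Lemma \ref{l:moser}, applied to the successive $y$-derivatives of the equation) shows that $\partial_y^jv$ is bounded for $j\leq k.$ The same holds for $w$ by \eqref{eq:duhamel}, and thus $\partial_y^{k+1}\rho$ is bounded. By induction, all $y$-derivatives are bounded.

Since $(w-v)_t=-(\rho^2v_y)_y,$ the function $F$ is Lipschitz in time. Then so is $\rho,$ and $\rho_t+\rho^2v_y=\ell(t)$ for some function $\ell.$ Dividing by $\rho^2,$ integrating over $[0,M]$ and using $\int_0^M\eta=M,$ we get $\ell=0.$

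Hence $(\rho,v)$ solves \eqref{eq:lag}, and the equations show that it is also smooth in time. Conditions \eqref{eq:bc}, \eqref{eq:sign} and \eqref{eq:boot} follow from the construction, \eqref{eq:mp} and the definition of $\cU.$

\subsubsection*{Step 4: conclusion}
By Step 3 and Proposition \ref{p:apriori}, none of the maps $\cT(\theta,\cdot)$ has a fixed point on $\partial\cU.$ For $\theta=0,$ we have $w_T=0,$ hence $v=w=0$ and $\cT(0,\cdot)\equiv1\in\cU.$ By homotopy invariance \cite[Chap. 2]{Deimling}, the Leray-Schauder degree of ${\rm Id}-\cT(1,\cdot)$ on $\cU$ at $0$ equals one. So $\cT(1,\cdot)$ has a fixed point. \qed

\section{Smoothness up to the pinch-off}\label{s:smooth}

In this section, $(\rho,v)$ is a $1$-admissible solution. Since $v\geq0$ and $v(t,0)=0,$ we have $v_y(t,0)\geq0.$ Therefore,
\begin{equation}\label{eq:mono}
t\mapsto h(t,0)\quad\hbox{is nonincreasing.}
\end{equation}

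\subsection{The lifetime of the threads}

\begin{lem}\label{l:life}
If $\lambda_0$ is small enough in terms of $b,$ then for all $n\in\{0,\dots,N\},$
\begin{align}
h(t,y)&\leq3\lambda_n^{40}&&\hbox{if }\ T-t\leq\lambda_n^{39}\ \hbox{ and }\ 0\leq y\leq m_n/2,\label{eq:thin}\\
h(t,0)&\geq\lambda_n^{40}/6&&\hbox{if }\ T-t\geq\lambda_n^{39}.\label{eq:thick}
\end{align}
\end{lem}

\begin{proof}
We write $\lambda$ for $\lambda_n,$ and assume that $\lambda_0^{32}\leq y_*.$

Let $T-t\leq\lambda^{39}.$ We first show that the thread is already long at time $t.$ For $m_n\leq y\leq\lambda^{32},$ Inequalities \eqref{eq:steps} give $\Psi(T,y)\geq A(\lambda-\lambda^{80}).$ As $\Psi_t\leq2,$ we deduce from \eqref{eq:id} and \eqref{eq:Phi} that
$$\rho(t,y)\geq\Psi-\Phi\geq\frac9{10}(\lambda-\lambda^{80})-2\lambda^{39}-C_1\lambda^{24}\geq\frac\lambda2\cdotp$$
On the other hand, $\rho(T,\cdot)\leq AS_N\leq2\lambda^{80}$ on $[0,m_n/2].$ So for all $y$ in the interval $J:=[\lambda^{32}/2,\lambda^{32}],$
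$$X(t,y)\leq X(t,m_n)+2\lambda^{31}\andf X(T,y)\geq X(T,m_n/2)\geq\lambda^{30}/4.$$
Moreover,
$$\frac1{|J|}\int_J\bigl(X(T,y)-X(t,y)\bigr)\,dy\leq2\lambda^{-32}\int_t^T\Phi(\tau,\lambda^{32})\,d\tau\leq2C_1\lambda^{31}.$$
Combining these three inequalities, we obtain
$$X(t,m_n)\geq\frac{\lambda^{30}}4-2(C_1+1)\lambda^{31}\geq\frac{\lambda^{30}}5\cdotp$$
Hence $\rho(t,y')\leq5\lambda^{80}$ for some $y'\in[0,m_n],$ and
$$\rho(t,0)\leq\rho(t,y')+\Phi(t,y')\leq6\lambda^{80}.$$

Now let $y\leq m_n/2.$ If $\Psi(\tau,y)>2\lambda^{80}$ at some time $\tau,$ then $\Psi>\Phi$ at that point, and \eqref{eq:id} gives $\Psi_t>0.$ The inequality would thus persist until time $T,$ where it is false. So $\Psi(\cdot,y)\leq2\lambda^{80},$ and $\rho(t,y)\leq\rho(t,0)+\Psi\leq8\lambda^{80}.$ This proves \eqref{eq:thin}.

To get \eqref{eq:thick}, take $y=m_n/2.$ By \eqref{eq:boot}, we have $h(\cdot,y)\geq\lambda^{40}/5.$ Hence \eqref{eq:id} and \eqref{eq:mono} give
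$$0\leq\Psi(t,y)\leq2\lambda^{80}-(T-t)\Bigl(\frac{\lambda^{40}}5-h(t,0)\Bigr).$$
If $T-t\geq\lambda^{39},$ it follows that $h(t,0)\geq\lambda^{40}/5-2\lambda^{41}\geq\lambda^{40}/6.$
\end{proof}

From now on, $\lambda_0$ is fixed. Constants may depend on $b$ and $\lambda_0,$ but not on $M,$ $T,$ $N$ or on the solution.

\subsection{Estimates of higher order}

Let
$$d(t,y):=\min\bigl\{1,\ T-t+\dist(y,2M\Z)+m_N\bigr\}.$$
We say that a quantity $f(t,y)$ is \emph{tempered} if $|f|\leq Cd^{-p}$ on $[0,T]\times\R$ for some constants $C$ and $p.$ Sums and products of tempered quantities are tempered.

The second part of the next lemma says that solving the equation of $w$ backward in time preserves this property.

\begin{lem}\label{l:damp}
The function $1/\rho$ is tempered. Furthermore, for all $p\geq0,$ $y\in\R$ and $0\leq t\leq t'\leq T,$
\begin{equation}\label{eq:damp}
E(t,t',y)\,d(t',y)^{-p}\leq C_p\,e^{-(t'-t)/6}\,d(t,y)^{-230p}.
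\end{equation}
\end{lem}

\begin{proof}
By symmetry, we may assume that $y\in[0,M].$

In view of \eqref{eq:boot} and \eqref{eq:out}, the first assertion will follow if $\rho(t,y)$ is bounded from below by a constant times a power of $s:=\min(1,T-t),$ for $y\leq y_*.$ If $s<\lambda_N^{39},$ then
$$\rho\geq\lambda_N^{80}/10\geq s^3/10.$$
Otherwise, let $n\leq N$ be the smallest integer with $\lambda_n^{39}\leq s.$ By \eqref{eq:Phi} and \eqref{eq:boot}, we have $\rho(t,0)\leq\rho+\Phi\leq2\rho(t,y).$ So \eqref{eq:thick} gives $\rho(t,y)\geq\lambda_n^{80}/72.$ If $n=0,$ this lower bound is a constant. If $n\geq1,$ then $s<\lambda_{n-1}^{39},$ whence $\lambda_n^{80}=\lambda_{n-1}^{6400}\geq s^{165}.$

Let us turn to \eqref{eq:damp}. As $\kappa\geq1/3,$ it is enough to prove that
$$\sqrt{E(t,t',y)}\;d(t',y)^{-p}\leq C_p\,d(t,y)^{-230p}.$$
This is obvious if $d(t',y)>m_0/2.$ If not, there is $n<N$ such that
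$$\lambda_n^{8800}/2=m_{n+1}/2<d(t',y)\leq m_n/2.$$
In particular, $y\leq m_n/2$ and $T-t'\leq\lambda_n^{39}/2.$ There are two cases.
\begin{itemize}
\item If $T-t\leq\lambda_n^{39},$ then $d(t,y)\leq2\lambda_n^{39}.$ The inequality follows from $39\cdot230\geq8800.$
\item If $T-t>\lambda_n^{39},$ then $[t,t']$ contains an interval of length $\lambda_n^{39}/2$ on which $\kappa(\cdot,y)\geq\lambda_n^{-40}/6,$ by \eqref{eq:thin}. So the left-hand side is at most $2^p\lambda_n^{-8800p}e^{-1/(24\lambda_n)},$ which is bounded independently of $n.$\qedhere
\end{itemize}
\end{proof}

\begin{prop}\label{p:temp}
The functions $\rho$ and $v,$ and all their derivatives in $t$ and $y,$ are tempered.
\end{prop}

\begin{proof}
Thanks to \eqref{eq:lag}, it suffices to consider $y$-derivatives. We extend $v$ by zero for $t<0,$ and set
$$Q_k(t,y):=(t-r,t]\times(y-r,y+r)\with r:=2^{-k-2}d(t,y).$$
On this set, $d\geq d(t,y)/2.$ We prove by induction on $k$ that the following quantities are tempered:
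\begin{equation}\label{eq:ind}
\partial_y^j\rho\ \ (j\leq k),\qquad\partial_y^jv,\ \partial_y^jw\ \ (j<k),\qquad\|\partial_y^kv\|_{L^2(Q_k(t,y))}.
\end{equation}
For $k=0,$ this follows from \eqref{eq:boot} and \eqref{eq:L4}.

Assume that it holds for some $k.$ The function $f:=\partial_y^kv$ satisfies
$$f_t=\bigl(\rho^2f_y+k(\rho^2)_yf+g\bigr)_y\with g:=\partial_y^kh+\sum_{j=2}^k\binom kj\partial_y^j(\rho^2)\,\partial_y^{k+1-j}v.$$
The coefficients $\rho^{\pm2},$ $k(\rho^2)_y$ and $g$ are tempered. As $f(0)=0,$ the equation extends to $t<0$ if we replace it there by $f_t=f_{yy}.$ Lemma \ref{l:moser}, applied on $Q_k(t,y),$ shows that $\partial_y^kv$ and $\|\partial_y^{k+1}v\|_{L^2(Q_{k+1}(t,y))}$ are tempered.

Next, we have
$$-(\partial_y^kw)_t+\kappa\,\partial_y^kw=R:=\kappa\,\partial_y^kv+\sum_{j=1}^k\binom kj\partial_y^j\kappa\;\partial_y^{k-j}(v-w),$$
and $R$ is tempered. On $[0,M],$ the final value $\partial_y^kw(T)=AS_N^{(k+1)}$ is supported in the intervals $[m_n/2,m_n]$ with $n\leq N.$ On such an interval, it is bounded by $C_km_n^{-k-1},$ while $d(T,y)\leq2m_n.$ Hence it is bounded by a constant times $d(T,y)^{-k-1}.$ Since
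$$\partial_y^kw(t,y)=E(t,T,y)\,\partial_y^kw(T,y)+\int_t^TE(t,t',y)R(t',y)\,dt',$$
Inequality \eqref{eq:damp} ensures that $\partial_y^kw$ is tempered.

Finally, $\partial_y^{k+1}\rho=\partial_y^kw-\partial_y^kv$ is tempered, which gives \eqref{eq:ind} at rank $k+1.$
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

Fix $T\geq1.$ If $\Omega=\R/2M\Z,$ we take $b=\min(1,M/2)$ and keep $M$ fixed. If $\Omega=\R,$ we take $b=1$ and $M=N+2.$ In both cases, Proposition \ref{p:exist} provides a sequence of solutions indexed by $N.$

\subsubsection*{Step 1: passing to the limit}
Let $\delta>0,$ and consider the set where $T-t+\dist(y,2M\Z)\geq\delta.$ By Lemma \ref{l:damp} and Proposition \ref{p:temp}, the functions $\rho,$ $1/\rho,$ $v$ and all their derivatives are bounded on this set, independently of $N$ and $T.$

Hence a subsequence converges in $\cC^\infty_{loc}$ on $([0,T]\times\Omega)\setminus\{(T,0)\}.$ Its limit is a solution of \eqref{eq:lag} with $v(0)=0$ which obeys the same bounds. It also satisfies \eqref{eq:sign}, \eqref{eq:X}, \eqref{eq:mono}, the inequalities $y^\beta/10\leq\rho$ on $[0,b]$ and $\rho\leq2,$ and \eqref{eq:thin} for every $n\in\N.$ In particular, $h(t,y)$ tends to $0$ as $(t,y)$ tends to $(T,0).$

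The Eulerian position $x=X(t,y)$ satisfies $y\leq X(t,y)\leq40y^{1-\beta}$ on $[0,b].$ Thus $x$ is close to $0$ if and only if $y$ is, uniformly in time. Besides, $X(t,y)=X(0,y)+\int_0^tv$ is smooth away from $(T,0),$ and $X_y\geq1/2.$ So we get a solution of \eqref{eq:jet} with all the pointwise properties in the statement.

\subsubsection*{Step 2: the size of the initial data}
For the approximate solutions, \eqref{eq:id} gives
$$\int_0^T\bigl(h(t,y)-h(t,0)\bigr)\,dt\leq\Psi(T,y)\leq2.$$
As $\eta$ has mean value $1$ on $[0,M],$ Jensen's inequality shows that the mean value of $h=\eta^{-1/2}$ is at least $1.$ Averaging in $y$ and using \eqref{eq:mono}, we find $h(0,0)\geq1-2/T.$

Now, $\eta_0:=\eta(0,\cdot)$ is nonincreasing on $[0,M],$ and it is uniformly bounded because $d(0,\cdot)\equiv1.$ Hence
$$\eta_0\leq1+C/T,$$
and this is inherited by the limit.

On the torus, $\eta_0-1$ has zero mean, so its $L^1$ norm is $O(1/T).$ On the line, $\eta_0$ is nonincreasing on $\R_+$ and $0\leq\int_0^y(\eta_0-1)\leq L$ for all $y\geq0.$ This forces $\eta_0\geq1$ and $\|\eta_0-1\|_{L^1(\R)}\leq2L.$ In both cases, $\|\eta_0-1\|_{L^{3/2}}\leq CT^{-1/3}.$

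The functions $\eta_0^{\pm1}$ and their derivatives are bounded independently of $T.$ Therefore, in the Eulerian variable, $f:=h_0-1$ satisfies
$$\|f\|_{L^{3/2}}\leq CT^{-1/3}\andf\|f\|_{W^{k,\infty}}\leq C_k\quad\hbox{for all }\ k.$$
Then \eqref{eq:small} follows from the Gagliardo-Nirenberg inequality
$$\|\partial_x^kf\|_{L^2}\leq C_k\|f\|_{L^{3/2}}^{3/4}\|f\|_{W^{4k,\infty}}^{1/4}.$$

\subsubsection*{Step 3: Sobolev regularity}
On the line, we still have to check that the solution stays in $H^k.$ Let $T'<T.$ The pair $(a,v)$ with $a:=\eta-1$ solves
$$a_t=v_y,\qquad v_t=(\rho^2v_y-qa)_y\with q:=\frac{\rho}{1+h}\cdotp$$
On $[0,T']\times\R,$ the functions $a,$ $v,$ $q$ and $\rho^{\pm1}$ are bounded with all their derivatives. We regard these equations as a linear system. The energy method shows that
$$Z_k:=\sum_{j\leq k}\int_\R e^{-\eps|y|}\bigl(|\partial_y^ja|^2+|\partial_y^jv|^2\bigr)\,dy$$
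satisfies $\frac d{dt}Z_k\leq C_{k,T'}Z_k,$ uniformly in $\eps\in(0,1].$

Letting $\eps\to0,$ we get $(a,v)\in L^\infty(0,T';H^k)$ for all $k.$ Continuity in time follows from the equations. These properties are preserved when going back to Eulerian coordinates, and the proof is complete. \qed

\section{Rough jets}\label{s:rough}

Here we prove Theorem \ref{thm:rough}. The argument compares pairs of particles, in the spirit of Pego's work on viscoelasticity \cite{Pego}.

\subsection{Finite energy solutions}

Any finite energy solution satisfies
$$\frac d{dt}\int_\T\Bigl(\frac{v^2}2+2\sqrt\eta\Bigr)+\int_\T\rho^2v_y^2=0\andf\frac d{dt}\int_\T\eta=0.$$
In particular, $\|v(t)\|_{L^2}\leq K$ for some $K$ depending only on the data.

Integrating \eqref{eq:lag} in time gives $\partial_y(\rho-\rho_0-\int_0^th)=v_0-v.$ Hence, for all $y$ and $y'$ with $|y-y'|\leq1,$ the function
$$\Delta(t):=\rho(t,y)-\rho(t,y')+\int_{y'}^yv(t,\cdot)$$
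satisfies
\begin{equation}\label{eq:two}
\Delta'=h(t,y)-h(t,y')\andf\bigl|\Delta-\rho(t,y)+\rho(t,y')\bigr|\leq B:=K|y-y'|^{1/2}.
\end{equation}
Since $\min\rho(t)\leq(\int_\T\eta_0)^{-1},$ we deduce that $\max\rho(t)\leq C+\int_0^t\sqrt{\max\rho}.$ Thus $\rho\leq C(1+t)^2.$

Consider a bounded time interval on which $\rho$ is bounded away from zero. By \eqref{eq:two} and Gronwall's lemma, $\rho$ has a modulus of continuity in $y.$ It also has one in $t,$ because $\eta_t=v_y$ and $\|v\|_{L^2}\leq K.$ These moduli depend only on the length of the interval, on $K,$ on the bounds for $\rho$ and on the modulus of continuity of $\rho_0.$

Let us apply this to the solutions with mollified data, which remain smooth as long as $\rho$ stays away from zero \cite{CDNP}. We find a common time interval on which $\rho\geq\frac12\min\rho_0.$ Along a subsequence, the densities converge uniformly and the velocities converge weakly in $L^2(H^1).$ This yields a local finite energy solution, and hence a maximal one.

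The same bounds show that a solution with $\inf\rho>0$ on a bounded interval $[0,T^*)$ has a limit in $\cC(\T)\times L^2(\T)$ at time $T^*,$ and can thus be continued. It only remains to prove that no finite energy solution is global.

\subsection{Almost every particle has a thinner neighbor}

Let $n_0$ be a large integer. Denote by $n(y)$ the first $n\geq n_0$ such that $\dist(10^ny,\Z)\geq1/10.$ If $\dist(10^ny,\Z)<1/10,$ then the $(n+1)$-th decimal digit of $y$ is $0$ or $9.$ Hence $n(y)$ is finite almost everywhere, and
\begin{equation}\label{eq:digits}
\bigl|\{y\in\T:\ n(y)=n\}\bigr|\leq5^{n_0-n}.
\end{equation}

Let $n=n(y),$ and let $y'$ be a point of $10^{-n}\Z$ nearest to $y.$ Then $10^{-n-1}\leq|y-y'|\leq10^{-n}.$ The terms of index at least $n$ in $W_\sigma$ vanish at $y'$ and are nonnegative at $y.$ As $10^{1-\sigma}>3,$ we get
$$W_\sigma(y)-W_\sigma(y')\geq|y-y'|\Bigl(10^{n(1-\sigma)}-\sum_{k<n}10^{k(1-\sigma)}\Bigr)\geq\frac{10^{-n\sigma}}{20}\cdotp$$
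Recall that $\bar\rho_0\in\cC^{1/2}$ and $\sigma<1/2.$ So we can fix $n_0$ such that, for almost every $y,$
\begin{equation}\label{eq:gap}
\rho_0(y)-\rho_0(y')\geq2B+g(y)\with g(y):=\frac\delta{40}\,10^{-\sigma n(y)}.
\end{equation}
By \eqref{eq:digits}, the function $1/g$ is integrable.

\subsection{The proof of Theorem \ref{thm:rough}}

Assume that there is a global finite energy solution, and take $y$ and $y'$ as above. By \eqref{eq:gap}, we have $\Delta(0)\geq B+g(y).$ According to \eqref{eq:two}, the function $\Delta$ increases as long as $\Delta>B.$ So for all $t\geq0,$
$$\rho(t,y)\geq\rho(t,y)-\rho(t,y')\geq\Delta(t)-B\geq g(y)\andf\Delta'(t)\geq\frac{g(y)}2\sqrt{\eta(t,y)}.$$
In particular, $\eta(t,y)\leq1/g(y).$

If $\Delta$ is unbounded, then $\eta(t,y)\to0$ as $t\to\infty.$ If $\Delta$ is bounded, then $\sqrt{\eta(\cdot,y)}$ is integrable on $\R_+,$ and so is $\eta(\cdot,y).$ In both cases,
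$$\lim_{t\to\infty}\frac1t\int_0^t\eta(\tau,y)\,d\tau=0.$$
Since $1/g$ is integrable, dominated convergence gives
$$\int_\T\eta_0=\frac1t\int_0^t\!\!\int_\T\eta\ \longrightarrow\ 0\quad\hbox{as }\ t\to\infty,$$
which is absurd. \qed

\section{Appendix}

The local boundedness of weak solutions to parabolic equations is classical, see \cite[Chap. III]{LSU}. We used the fact that the bound depends polynomially on the coefficients. In the statement below, $Q_r:=(-r,0]\times(-r,r).$

\begin{lem}\label{l:moser}
Let $\Lambda\geq1$ and $0<r\leq1.$ Let $f\in L^\infty_tL^2_y\cap L^2_tH^1_y$ be a weak solution on $Q_r$ of
$$f_t=(a_2f_y+a_1f+a_0)_y\with\Lambda^{-1}\leq a_2\leq\Lambda\andf|a_0|,|a_1|\leq\Lambda.$$
Then, for an absolute constant $C,$
$$\|f\|_{L^\infty(Q_{r/2})}+\|f_y\|_{L^2(Q_{r/2})}\leq C(\Lambda/r)^C\bigl(1+\|f\|_{L^2(Q_r)}\bigr).$$
\end{lem}

\begin{proof}
We keep track of the constants in Moser's iteration. Let $F:=(1+f^2)^{1/2},$ $p\geq2$ and $r/2\leq r'<r''<r.$ Let $\phi$ be a cut-off function equal to $1$ on $Q_{r'},$ vanishing outside $Q_{r''},$ and with first derivatives bounded by $2/(r''-r').$

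We test the equation with $\phi^2F^{p-2}f.$ The derivative of $F^{p-2}f$ with respect to $f$ lies between $F^{p-2}$ and $(p-1)F^{p-2},$ and $|a_1f+a_0|\leq2\Lambda F.$ So Young's inequality gives
$$\sup_t\int\phi^2F^p+\iint\phi^2F^{p-2}f_y^2\leq\Gamma\iint_{Q_{r''}}F^p\with\Gamma:=C\Bigl(\frac{p\Lambda}{r''-r'}\Bigr)^C.$$
For $p=2,$ this is the desired bound on $f_y.$

Next, we apply the inequality $\iint G^6\leq C(\sup_t\int G^2)^2\iint G_y^2$ to $G:=\phi F^{p/2}.$ After increasing $C,$ we get
$$\|F\|_{L^{3p}(Q_{r'})}\leq\Gamma^{1/p}\|F\|_{L^p(Q_{r''})}.$$
We iterate with $p_j=2\cdot3^j$ and the radii $r_j=(1/2+2^{-j-2})r.$ Since $\sum_j(j+1)/p_j$ converges, the product of the constants is at most $C(\Lambda/r)^C.$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLS} M.P. Brenner, J.R. Lister and H.A. Stone: Pinching threads, singularities and the number $0.0304\ldots$, {\it Phys. Fluids}, {\bf 8} (1996), 2827--2836.

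\bibitem{BSN} M.P. Brenner, X.D. Shi and S.R. Nagel: Iterated instabilities during droplet fission, {\it Phys. Rev. Lett.}, {\bf 73} (1994), 3391--3394.

\bibitem{BD} D. Bresch and B. Desjardins: Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, {\it Comm. Math. Phys.}, {\bf 238} (2003), 211--223.

\bibitem{BH} C. Burtea and B. Haspot: New effective pressure and existence of global strong solution for compressible Navier-Stokes equations with general viscosity coefficient in one dimension, {\it Nonlinearity}, {\bf 33} (2020), 2077--2105.

\bibitem{CLZ} G.-Q. Chen, L. Liu and S. Zhu: Development of implosions of solutions to the three-dimensional degenerate compressible Navier-Stokes equations, arXiv:2603.10141.

\bibitem{CDNP} P. Constantin, T.D. Drivas, H.Q. Nguyen and F. Pasqualotto: Compressible fluids and active potentials, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, {\bf 37} (2020), 145--180.

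\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa: Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.

\bibitem{Danchin} R. Danchin: The one-dimensional compressible Navier-Stokes equations in critical regularity spaces, arXiv:2603.15211.

\bibitem{Deimling} K. Deimling: {\it Nonlinear Functional Analysis}, Springer, 1985.

\bibitem{Eggers} J. Eggers: Universal pinching of 3D axisymmetric free-surface flow, {\it Phys. Rev. Lett.}, {\bf 71} (1993), 3458--3460.

\bibitem{ED} J. Eggers and T.F. Dupont: Drop formation in a one-dimensional approximation of the Navier-Stokes equation, {\it J. Fluid Mech.}, {\bf 262} (1994), 205--221.

\bibitem{Fontelos} M.A. Fontelos: Break-up and no break-up in a family of models for the evolution of viscoelastic jets, {\it Z. Angew. Math. Phys.}, {\bf 54} (2003), 84--111.

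\bibitem{Haspot} B. Haspot: Existence of global strong solution for the compressible Navier-Stokes equations with degenerate viscosity coefficients in 1D, {\it Math. Nachr.}, {\bf 291} (2018), 2188--2203.

\bibitem{HS} D. Hoff and J. Smoller: Non-formation of vacuum states for compressible Navier-Stokes equations, {\it Comm. Math. Phys.}, {\bf 216} (2001), 255--276.

\bibitem{Kanel} Ya.I. Kanel': On a model system of equations of one-dimensional gas motion, {\it Differ. Uravn.}, {\bf 4} (1968), 721--734.

\bibitem{KS} A.V. Kazhikhov and V.V. Shelukhin: Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, {\it J. Appl. Math. Mech.}, {\bf 41} (1977), 273--282.

\bibitem{LSU} O.A. Ladyzhenskaya, V.A. Solonnikov and N.N. Ural'tseva: {\it Linear and Quasilinear Equations of Parabolic Type}, American Mathematical Society, 1968.

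\bibitem{LL} J.-M. Lasry and P.-L. Lions: Mean field games, {\it Jpn. J. Math.}, {\bf 2} (2007), 229--260.

\bibitem{MV} A. Mellet and A. Vasseur: Existence and uniqueness of global strong solutions for one-dimensional compressible Navier-Stokes equations, {\it SIAM J. Math. Anal.}, {\bf 39} (2008), 1344--1365.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel: On the implosion of a compressible fluid II: singularity formation, {\it Ann. of Math.}, {\bf 196} (2022), 779--889.

\bibitem{Papa} D.T. Papageorgiou: On the breakup of viscous liquid threads, {\it Phys. Fluids}, {\bf 7} (1995), 1529--1544.

\bibitem{Pego} R.L. Pego: Phase transitions in one-dimensional nonlinear viscoelasticity: admissibility and stability, {\it Arch. Rational Mech. Anal.}, {\bf 97} (1987), 353--394.

\bibitem{Renardy} M. Renardy: Finite time breakup of viscous filaments, {\it Z. Angew. Math. Phys.}, {\bf 52} (2001), 881--887.

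\end{thebibliography}

\end{document}
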